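\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\br}{\mathbf r}
\newcommand{\sM}{\mathsf M}
\newcommand{\ii}{\mathrm i}
\newcommand{\Ai}{\mathrm{Ai}}
\newcommand{\Cov}{\operatorname{Cov}}

\title[Soft edge expansions for all $\beta$]{Soft edge expansions to all orders for the Gaussian and Laguerre ensembles with general $\beta$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For even $\beta$, the soft edge density of the Gaussian and Laguerre $\beta$ ensembles is known to converge at rate $N^{-2/3}$ when suitably centred. We prove for every $\beta>0$ that the law of the whole edge point process has a complete expansion in powers of a parameter $h\asymp N^{-2/3}$. It holds in total variation, uniformly in the Laguerre parameter. Each correction to the density, or to the distribution of the $k$-th largest eigenvalue, is a differential operator with polynomial coefficients applied to the limit, as conjectured by Bornemann for the classical $\beta$. We compute the first correction and show that no affine rescaling removes it. An expansion with leading correction $O(N^{-2/3})$ is also obtained for regular analytic one-cut potentials.
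\end{abstract}
\maketitle

\section{Introduction}
After centring and scaling, the largest eigenvalues of many random matrices have a limit law that depends only on the Dyson index $\beta$. Applications, in multivariate statistics for instance, involve a finite dimension $N$. One then wants to know which scaling brings the finite system closest to the limit, and what form the remaining difference takes.

We consider these questions for the eigenvalue probability density proportional to
\begin{equation}\label{pdf}
\prod_{l=1}^N w_\beta(x_l)\prod_{j<k}|x_k-x_j|^\beta,\qquad
w_\beta(x)=\begin{cases}e^{-\beta x^2/2},&\text{Gaussian}\\
x^{\beta a/2}e^{-\beta x/2}\chi_{x>0},&\text{Laguerre},\end{cases}
\end{equation}
where $\beta>0$ and $a>-2/\beta$. Ram\'irez, Rider and Vir\'ag \cite{RRV} proved that any fixed number of the scaled largest eigenvalues converge jointly in law to the largest points of the Airy$_\beta$ process. The top point has the Tracy--Widom distribution $F_\beta$, and $\log(1-F_\beta(t))\sim-\frac23\beta t^{3/2}$ as $t\to\infty$.

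The rate $N^{-2/3}$ was found for $\beta=1,2$ in \cite{EK,JM,Ma}. Forrester and Trinh \cite{FT} obtained it for the density when $\beta$ is even, with $a$ fixed or proportional to $N$, and expressed the correction as a $\beta$-fold integral. Bornemann \cite{Bo1,Bo2,Bo3} then discovered expansions for $\beta=1,2,4$ whose terms are polynomial combinations of derivatives of the limit. In those papers the expansions of distribution functions are proved through ten terms for $\beta=2$ and are conjectural for $\beta=1,4$. Uniformity in $a$ is also conjectured there. For $\beta=2$, expansions to all orders and for more general weights are now available \cite{LMZ}; see also \cite{TWc}. Forrester, Rahman and Shen \cite{FRS} found similar features in the differential equation for the Gaussian density at $\beta=6$, and suggested that they extend to the $\beta$ ensembles. For general $\beta$ there are quantitative approximations at the level of operators \cite{Kw}, but we know of no result giving a correction term.

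To state our results we use Bornemann's parameters, with the shift of $N$ written for general $\beta$ as in \cite{FRS}. Put
\[
q=1-2/\beta,\qquad p=N+a-q,\qquad N'=N+q/2,\qquad p'=p+q/2,
\]
so that $p$ ranges over $(N-1,\infty)$. In the Laguerre case set
\begin{equation}\label{scale}
\mu=(\sqrt{N'}+\sqrt{p'})^2,\quad
h=\frac14\Big(\frac1{\sqrt{N'}}+\frac1{\sqrt{p'}}\Big)^{4/3},\quad
\tau=\frac{4\sqrt{N'p'}}{\mu},\quad \sigma=\mu\tau h .
\end{equation}
In the Gaussian case set $\mu=\sqrt{2N'}$, $h=\frac14N'^{-2/3}$, $\tau=0$, $\sigma=2^{-1/2}N'^{-1/6}$. Always $0\le\tau\le1$ and $h\asymp N^{-2/3}$. Let $\E_N$ denote expectation for the points $y_i=(x_i-\mu)/\sigma$, and $\E_\infty$ expectation for the Airy$_\beta$ process. Let $n(t)$ be the number of points in $(t,\infty)$.

\begin{theorem}\label{T1}
There are operators $\mathcal P_j=\sum_{k=1}^{2j}P_{j,k}\,\partial_t^k$, with $P_{j,k}\in\mathbb Q[t,\tau,1/\beta]$ and
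\begin{equation}\label{P1}
\mathcal P_1=\frac{1-2\tau}{5}\,t^2\partial_t+\frac{\tau-3}{5\beta}\,\partial_t^2,
\end{equation}
such that the following holds. Let $\beta>0$, let $F$ be a function of polynomial growth on $\mathbb Z_{\ge0}$, and put $u_N(t)=\E_NF(n(t))$ for $N\le\infty$. Then $u_\infty$ is smooth, and for all $m$ and $L$, as $N\to\infty$,
\begin{equation}\label{uexp}
u_N(t)=u_\infty(t)+\sum_{j=1}^mh^j\,\mathcal P_ju_\infty(t)+O(h^{m+1}),
\end{equation}
uniformly in $t\ge-L$ and, in the Laguerre case, in $a>-2/\beta$. The expansion may be differentiated any number of times. In particular the scaled density has a complete expansion, beginning
\begin{equation}\label{dens}
\rho_N(t)=\rho_\infty(t)+h\Big(\frac{1-2\tau}5\,(t^2\rho_\infty(t))'+\frac{\tau-3}{5\beta}\,\rho_\infty''(t)\Big)+O(h^2).
\end{equation}
For the density and for the distribution of the largest eigenvalue, no further change of variable $t\mapsto(1+o(1))t+o(1)$ makes the distance to the limit $o(N^{-2/3})$ locally uniformly.
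\end{theorem}

This comes from a statement about the whole point process. Let $\cT_L$ consist of the observables $\Phi=F(\sum_i\phi_1(y_i),\dots,\sum_i\phi_r(y_i))$, where $\phi_j\in C_c^\infty((-L,\infty))$ and $F$ is smooth with each derivative of polynomial growth. Let $\cT_L^1$ be the subset with $|F|\le1$. The vector fields
\[
\ell_k=\sum_iy_i^{k+1}\frac{\partial}{\partial y_i}\quad(k\ge-1),\qquad[\ell_j,\ell_k]=(k-j)\ell_{j+k},
\]
act on $\cT_L$, and so does their universal enveloping algebra $\cU$. The monomial $\ell_{k_1}\cdots\ell_{k_r}$ has \emph{order} $r$ and \emph{weight} $\sum k_i$.

\begin{theorem}\label{T2}
There are $G_j\in\cU$ of order at most $2j$, with coefficients in $\mathbb Q[\tau,1/\beta]$ and
\begin{equation}\label{G1}
G_0=1,\qquad G_1=\frac{2\tau-1}5\,\ell_1+\frac{\tau-3}{5\beta}\,\ell_{-1}^2,
\end{equation}
such that for all $\beta>0$, $m$, $L$ and $D\in\cU$,
\begin{equation}\label{main}
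\sup_{\Phi\in\cT_L^1}\Big|\E_N[D\Phi]-\sum_{j=0}^mh^j\,\E_\infty[G_jD\Phi]\Big|=O(h^{m+1})
\end{equation}
in the Gaussian case, and in the Laguerre case uniformly in $a>-2/\beta$. On configurations in $(-L,\infty)$, each functional $\Phi\mapsto\E_\infty[D\Phi]$ is a signed measure with an $L^2$ density relative to Airy$_\beta$. Thus \eqref{main} is an expansion in total variation.
\end{theorem}

The last section of \cite{FT} asks about weights beyond the classical ones. Take $w_\beta=e^{-\beta NV/2}$, where $V$ is real analytic on $\mathbb R$, $V''$ is bounded below and $V(x)/\log|x|\to\infty$. Suppose that the equilibrium measure is $d\nu=Q(x)\sqrt{4-x^2}\,dx/2\pi$ on $[-2,2]$, with $Q>0$ there. Suppose too that $U=V-2\int\log|\cdot-y|\,d\nu(y)-\text{const}$, normalised to vanish on $[-2,2]$, is positive elsewhere.

\begin{theorem}\label{T3}
For such $V$ and every $\beta>0$ there are $c\in\mathbb R$ and $G_j^V\in\cU$ such that, with $y_i=(NQ(2))^{2/3}(x_i-2-c/N)$, for all $m$ and $L$,
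\[
\sup_{\Phi\in\cT_L^1}\Big|\E_N^V[\Phi]-\E_\infty[\Phi]-\sum_{j=2}^mN^{-j/3}\,\E_\infty[G_j^V\Phi]\Big|=O(N^{-(m+1)/3}).
\]
Moreover $G_2^V$ is a linear combination of $\ell_1$ and $\ell_{-1}^2$.
\end{theorem}

Loop equations describe how $\E_N$ varies with $p$ at fixed $N$, provided $p-N$ is large. The difficulty is to change $N$. We show that $\E_N$ is almost polynomial in $p$ near $p=N$, so that this description extends down to $p=N-1$. There one eigenvalue collapses to the origin and leaves a Laguerre ensemble of size $N-1$.

Several tools are borrowed. The recursive solution of loop equations follows Borot and Guionnet \cite{BG}, and their use for moment bounds follows Bourgade, Mody and Pain \cite{BMP}. That they determine the limit process is the theme of \cite{BH}. The tridiagonal estimates adapt \cite{RRV,LR,Zh}, and the deformation of potentials in Theorem \ref{T3} is in the spirit of \cite{BFG,Sh}.

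Section \ref{S2} compares \eqref{P1} with known cases. Section \ref{S3} analyses the loop equations and Section \ref{S4} constructs the $G_j$. The Laguerre case of Theorem \ref{T2} is proved in Section \ref{S5}. The Gaussian case and Theorem \ref{T1} follow in Section \ref{S6}, and Theorem \ref{T3} in Section \ref{S7}.

\section{The cases $\beta=1$ and $\beta$ even}\label{S2}
For $\beta=2$ one has $\rho_\infty=\Ai'^2-t\Ai^2$. The coefficient of $N^{-2/3}$ in \eqref{dens} is then
\[
-\tfrac1{20}\big(3t^2\Ai^2-2t\Ai'^2-3\Ai\,\Ai'\big),\qquad
\tfrac{2^{1/3}}{10}\big(3t^2\Ai^2-2t\Ai'^2+2\Ai\,\Ai'\big)
\]
in the Gaussian case and the Laguerre case with $a$ fixed, respectively. These are the expressions recorded in \cite[\S2]{FT}. For $\beta=1,2$ and all $\tau$, \eqref{P1} agrees with \cite[Tables 1 and 2]{Bo3}.

Each of the three scalings in \cite[Theorems 1 and 2]{FT} differs from ours by a map $t\mapsto(1+O(N^{-1}))t+O(N^{-4/3})$. Theorem \ref{T1} therefore extends those theorems to all $\beta>0$. It also evaluates their $\beta$-fold correction integrals in terms of $\rho_\infty$.

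\section{The loop equations}\label{S3}
Until Section \ref{S6} we consider the Laguerre case. Throughout, $N$ is large and constants do not depend on $N$ or $p$. Write
\[
\kappa=\beta/2,\quad d=p-N,\quad\epsilon=\sqrt h,\quad\gamma=\tau h,\quad\theta=\sqrt{N'/\mu},\quad g(y)=1+\gamma y,
\]
so that $x_i=\mu g(y_i)$. From \eqref{scale},
\begin{equation}\label{par}
\tau=4\theta(1-\theta),\quad\mu\sqrt{1-\tau}=|d|,\quad
\sigma^{-1}=\tfrac12\tau\epsilon,\quad\gamma=\tau\epsilon^2,\quad\mu^{-1}=\tfrac12\tau^2\epsilon^3,
\end{equation}
and $\sigma^{-1}=O(p^{-1/3})$, $\gamma=O(p^{-1/2})$.

The algebra $\cU$ acts on linear functionals from the right by $(\Lambda D)(\Phi)=\Lambda(D\Phi)$. We write $\Lambda=\cO(b)$ if $\sup_{\Phi\in\cT_L^1}|\Lambda(D\Phi)|=O(b)$ for every $L$ and every $D\in\cU$.

With $z=\mu\zeta$ and $\vartheta=\zeta\partial_\zeta$, put
\[
X(\zeta)=\sum_i\frac z{z-x_i}+\frac{d-z}2,\qquad
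\cD_\zeta=\sum_i\frac{zx_i}{z-x_i}\frac\partial{\partial x_i},\qquad
R(\zeta)=\sqrt{(1-\zeta)(1-\tau-\zeta)},
\]
where $R$ is cut along $[1-\tau,1]$ and positive for $\zeta<0$. Integration by parts along $\cD_\zeta$ produces no boundary terms, and gives the loop equation
\begin{equation}\label{loop}
\E\big[(X^2+q\vartheta X-\tfrac14\mu^2R^2)\Psi+\kappa^{-1}\cD_\zeta\Psi\big]=0
\end{equation}
for smooth $\Psi$ with polynomially bounded gradient. Direct differentiation gives
\begin{equation}\label{K}
\cD_\zeta X(\eta)=K[X](\zeta,\eta),\qquad K[f](\zeta,\eta):=\zeta\eta\,\partial_\eta\frac{f(\zeta)-f(\eta)}{\zeta-\eta}.
\end{equation}
Near the edge we use $s(w)=\gamma X(g(w))$ and $\widetilde\cD_w=\gamma^2\cD_{g(w)}$, for which these relations become
\begin{equation}\label{edge}
\begin{gathered}
\E\big[(s^2+qgs'-w(1+hw))\Psi+\kappa^{-1}\widetilde\cD_w\Psi\big]=0,\\
\widetilde\cD_ws(v)=g(w)g(v)\,\partial_v\frac{s(w)-s(v)}{w-v}.
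\end{gathered}
\end{equation}
Let $\delta=X-\mu R/2$, and let $\Sigma$ be the sector $|\arg(-\zeta)|<\pi/4$.

We also need the model of \cite{DE}. The numbers $\pm\sqrt{x_i}$ are the eigenvalues of the $2N\times2N$ symmetric tridiagonal matrix $\mathsf J$ with zero diagonal and independent positive off-diagonal entries $b_k$, where
\begin{equation}\label{tri}
\beta b_{2j-1}^2\sim\chi^2_{\beta(p-j+1)},\qquad\beta b_{2j}^2\sim\chi^2_{\beta(N-j)}.
\end{equation}
Each moment of $b_k-(\E b_k^2)^{1/2}$ is bounded uniformly in $k,N,p$.

\begin{proposition}\label{Pa}
Every moment of the following is uniformly bounded:
\textup{(i)} $|s(\ii)|$; \textup{(ii)} $Y_k=\sum_{y_i>-L-2}(1+|y_i|)^k$, for fixed $k,L$; \textup{(iii)} $|\delta(\zeta)|$, for $\zeta\in\Sigma$ and $d\ge1$.
\end{proposition}
\begin{proof}
(i) Up to a real constant, $s(w)=\sum_ig(y_i)/(w-y_i)-\epsilon w$, and $g(y_i)>0$. Hence
\begin{equation}\label{Im}
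|\operatorname{Im}s(\ii)|=\epsilon+\sum_i\frac{g(y_i)}{1+y_i^2},
\end{equation}
and both $|s'(\ii)|$ and $|\widetilde\cD_\ii s(\pm\ii)|$ are at most $C|s(\ii)|$. Take $w=\ii$ and $\Psi=s(\ii)^{k-1}s(-\ii)^{k+1}$ in \eqref{edge}. This gives $\E|s(\ii)|^{2k+2}\le C\,\E(1+|s(\ii)|)^{2k+1}$, and H\"older's inequality concludes.

(ii) By \eqref{Im} it suffices to bound the moments of $(y_{\max})_+$. We have $\sqrt{x_{\max}}=\sum b_kv_kv_{k+1}$ for some $v\ge0$ whose odd and even entries each form a unit vector. Put $v_k=0$ for $k>2N$. Bound $\E b_k$ by $\sqrt p$ for odd $k$ and by $\sqrt N-k/(4\sqrt N)$ for even $k$. Since $2v_kv_{k+1}=v_k^2+v_{k+1}^2-(\nabla v)_k^2$,
\[
\sum_k(\E b_k)v_kv_{k+1}\le\sqrt N+\sqrt p-\frac{\sqrt N}4\|\nabla v\|^2-\frac1{8\sqrt N}\sum_k(k-1)v_k^2 .
\]
Divide the indices into blocks of length $l=\lceil N^{1/3}\rceil$. Let $\sqrt l\,Z_j$ be the largest absolute partial sum of $b_k-\E b_k$ within block $j$. The $Z_j$ have bounded moments by the inequalities of Doob and Rosenthal. By summation by parts, block $j$ contributes to $\sum(b_k-\E b_k)v_kv_{k+1}$ at most
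\[
C\sqrt l\,Z_j\big(l^{-1}\|v\|_j^2+\|v\|_j\|\nabla v\|_j\big)\le\tfrac18\sqrt N\|\nabla v\|_j^2+CN^{-1/6}(1+Z_j^2)\|v\|_j^2,
\]
where the norms are over the block and the next index. Thus $N^{1/6}(\sqrt{x_{\max}}-\sqrt N-\sqrt p)\le CZ$, where $Z=\max_j(1+Z_j^2-c(j-1))_+$ has bounded moments. As $\sigma\asymp N^{-1/6}\sqrt\mu$, we get $y_{\max}\le C(1+Z^2)$.

(iii) The sum $X+\mu R/2$ consists of the terms $z/(z-x_i)$, $d/2$, $-z/2$ and $\mu R/2$, all with argument in $(-\pi/4,\pi/4)$. If $T\ge1/2$ is the sum of their moduli, then $|X+\mu R/2|\ge T/\sqrt2$. Also $|\vartheta X|$, $|\cD_\zeta X|$ and $|\cD_\zeta\bar X|$ are at most $T$. The choice $\Psi=\delta^{k-1}\bar\delta^k/(X+\mu R/2)$ in \eqref{loop} therefore gives $\E|\delta|^{2k}\le C\,\E(1+|\delta|)^{2k-1}$.
\end{proof}

Consider vector fields $W=\sum_iv(y_i)\partial_{y_i}$, where $v$ is smooth, vanishes on $(-\infty,-L-1]$, and has each derivative of polynomial growth. Call these \emph{admissible}. On $\cT_L$, each $\ell_k$ agrees with an admissible field.

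\begin{proposition}\label{Pb}
For admissible $W_1,\dots,W_r$ and $\Phi\in\cT_L$,
\[
|\E[\Psi\,W_1\cdots W_r\Phi]|\le C\|\Phi\|_{L^2}\max\|\Psi'\|_{L^4},
\]
where $\Psi'$ runs over the results of applying at most $r$ of the $W_j$ to $\Psi$. The constant depends on the fields only through their growth bounds. In particular $\E_N=\cO(1)$.
\end{proposition}
\begin{proof}
The adjoint of $W$ is $-W-S$, where
\[
S=\sum_iv'(y_i)+\kappa\sum_{i\ne j}\frac{v(y_i)-v(y_j)}{y_i-y_j}+\kappa\sum_iv(y_i)\Big(\frac{a\gamma}{g(y_i)}-\sigma\Big).
\]
Call a point near if it exceeds $-L-2$. The first sum and the pairs of near points contribute at most $CY_k^2$ for some $k$. The rest is
\[
2\kappa\sum_i\frac{v(y_i)}{g(y_i)}\big(s_*(y_i)+q\gamma/2\big),\qquad s_*(w)=s(w)-\sum_{j\text{ near}}\frac{g(w)}{w-y_j}.
\]
For $y\ge-L-1$ and $y_j\le-L-2$ we have $g(y)\ge1/2$ and $|y-y_j|\ge c|\ii-y_j|$. By \eqref{Im}, $s_*(y)-s_*(\ii)$ and each derivative of $s_*(y)$ are then $O((1+|y|)|s(\ii)|)$. Also $|s_*(\ii)|\le|s(\ii)|+CY_0$. Admissible fields move only near points. So $S$ and its derivatives along them are bounded by polynomials in $|s(\ii)|$ and some $Y_k$. Integrate by parts $r$ times and use Proposition \ref{Pa}.
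\end{proof}

For a finite list $I$ of points of $\Sigma$ put $\delta(I)=\prod_{\eta\in I}\delta(\eta)$ and $M(I)(\Phi)=\E[\delta(I)\Phi]$. Thus $M(\emptyset)=\E_N$. The two propositions give $M(I)=\cO(1)$ for $d\ge1$, and likewise $M(I)W=\cO(1)$ for admissible $W$. Taking $\Psi=\delta(I)\Phi$ in \eqref{loop}, and writing $R=R(\zeta)$,
\begin{multline}\label{rec}
M(\zeta,I)=-\frac{q\vartheta R}{2R}M(I)-\sum_{\eta\in I}\frac{K[R](\zeta,\eta)}{2\kappa R}M(I\setminus\eta)-\frac1{\kappa R}M(I)\frac{\cD_\zeta}\mu\\
-\frac1{\mu R}\Big(M(\zeta,\zeta,I)+q\vartheta M(\zeta,I)+\frac1\kappa\sum_{\eta\in I}K[M(\cdot,I\setminus\eta)](\zeta,\eta)\Big).
\end{multline}
Taylor expansion at the edge gives
\begin{equation}\label{Tay}
\frac{\cD_\zeta}\mu=\sum_{k\ge0}\frac{\gamma^k}\sigma c_k(\zeta)\ell_{k-1},\qquad
c_0=\frac\zeta{\zeta-1},\quad c_k=\frac{\zeta^2}{(\zeta-1)^{k+1}}\quad(k\ge1).
\end{equation}
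Substitute \eqref{Tay} and \eqref{par} in \eqref{rec}, with $0<\tau<1$. Each term on the right has fewer arguments or carries a positive power of $\epsilon$. Hence there is a unique formal solution $B(I)=\sum_{n\ge0}\epsilon^nB_n(I;\tau)$ with values in $\cU$ and $B(\emptyset)=1$. Its scalar part $B^0(I)$ solves \eqref{rec} without the $\cD_\zeta$ term, and is a power series in $1/\mu$.

By induction, the coefficients of $B_n(\zeta_1,\dots,\zeta_m)$ are holomorphic off the cut, and are polynomials in $\tau$, $\zeta_i$, $R(\zeta_i)^{\pm1}$ and $(\zeta_i-\zeta_j)^{-1}$. Put $\mathcal C(\zeta,I)=B(\zeta,I)-B^0(\zeta)B(I)$. A subscript $<n$ denotes truncation before $\epsilon^n$.

\begin{proposition}\label{Pc}
Let $d\ge N^{1/10}$. For each $n$, uniformly for $I$ of fixed length on the negative axis,
\begin{equation}\label{Mexp}
M(I)=\E_NB_{<n}(I)+\cO(p^{-n/30}).
\end{equation}
The coefficients of $\mathcal C(\zeta,I)$ vanish at $\zeta=0$ and $\zeta=\infty$. If $I=\emptyset$, or if $I$ and $\tau$ stay in compact subsets of $(-\infty,0)$ and $(0,1)$, then
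\begin{equation}\label{logcov}
\Cov\Big(\sum_i\log x_i,\ \delta(I)\,\cdot\,\Big)=\E_N\int_{-\infty}^0\mathcal C_{<n}(\zeta,I)\frac{d\zeta}\zeta+\cO(p^{-n/30}\log p).
\end{equation}
\end{proposition}
\begin{proof}
By Cauchy's estimates, $\vartheta$ and $K$ map bounded holomorphic functions on a sector to bounded functions on any narrower one. On $\Sigma$ we have $\mu|R|\ge d$ and $|R|^2\ge c|\zeta|(1+|\zeta|)$. So $\vartheta R/R$, $c_k/R$ and
\[
\frac{K[R](\zeta,\eta)}{R(\zeta)}=\eta\partial_\eta\frac{\zeta(\zeta+\eta-2+\tau)}{R(\zeta)(R(\zeta)+R(\eta))}
\]
are bounded on narrower sectors, uniformly in $\tau$. The remainder in \eqref{Tay} after $k\ge1$ terms is $\gamma^k\sigma^{-1}c_k$ times the field with $v=y^k(\zeta-1)/(\zeta-g(y))$. After a cut-off this is admissible, uniformly in $\zeta$.

The factor $1/(\mu R)$ has formal order $\epsilon^3$ and size $O(p^{-1/10})$. The factor $\gamma^k/\sigma$ has formal order $\epsilon^{2k+1}$ and size $O(p^{-1/3-k/2})$. So each formal power of $\epsilon$ gains at least $p^{-1/30}$. Substitute \eqref{rec} into itself until every term has no arguments left or has order at least $\epsilon^n$. This takes finitely many steps and proves \eqref{Mexp}.

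The same bounds show that $B_n$ is bounded on a sector. Induction in \eqref{rec} then gives $B(0,I)=0$ and $B(\zeta,I)=-\frac q2B(I)+O(1/\zeta)$. Hence $\mathcal C$ vanishes at $0$ and $\infty$.

Since $\int_{-b}^0dz/(z-x)=\log x-\log(x+b)$, the left side of \eqref{logcov} is $\int_{-\infty}^0\Cov(\delta(\zeta),\delta(I)\,\cdot\,)\,d\zeta/\zeta$. By \eqref{Mexp} this covariance is $\E_N\mathcal C_{<n}+\cO(p^{-n/30})$. It remains to see that both it and $\E_N\mathcal C_{<n}$ are $\cO(p^C\min(|\zeta|,|\zeta|^{-1}))$. For $\mathcal C_{<n}$ this follows from its algebraic form, the bound $1-\tau\ge cp^{-2}$ and the Schwarz lemma. For the covariance apply Proposition \ref{Pb}, replacing $\delta(\zeta)$ by $\sum z/(z-x_i)$ or by $\sum x_i/(z-x_i)$. The required moments are polynomially bounded. Indeed $\sum x_i$ is gamma distributed, and for $Y=\sum1/x_i$ integration by parts along $\sum\partial_{x_i}$ gives $(\kappa a-k+1)\E Y^k\le\kappa N\,\E Y^{k-1}$.
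\end{proof}

The density \eqref{pdf} depends on $p$ through $\prod x_i^{\kappa p}$, and the $y_i$ depend on it through $\mu,\sigma$. So for $d\ge N^{1/10}$,
\begin{equation}\label{evol}
\begin{gathered}
\partial_p\E_N=\E_NA_{<n}+\cO(p^{-n/30}\log p),\\
A=-\frac{\partial_p\mu}\sigma\ell_{-1}-\frac{\partial_p\sigma}\sigma\ell_0+\kappa\int_{-\infty}^0\mathcal C(\zeta)\frac{d\zeta}\zeta .
\end{gathered}
\end{equation}
Here $A$ is a power series in $\epsilon$ with coefficients depending on $\theta\in(0,\frac12)$. Its first two terms are of order $\epsilon$ and $\epsilon^3$. As $p'=N'(1/\theta-1)^2$ and $4h=(N'(1-\theta)^2)^{-2/3}$, at fixed $N$ we have
\begin{equation}\label{dp}
\partial_p=-4\theta^3\epsilon^3\cN,\qquad\cN=(1-\theta)\partial_\theta+\tfrac43h\partial_h .
\end{equation}
Accordingly we define $\widehat A$ by $A=-4\theta^3\epsilon^3\widehat A$.

\section{The correction terms}\label{S4}
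From its definition, $\widehat A$ could contain odd or negative powers of $\epsilon$, and could be singular at $\theta=\frac12$. We rule this out by finding a formal solution of \eqref{evol} whose dependence on $h$ and $\tau$ is evident.

Write $\langle\delta(I)\rangle=B^0(I)$, and extend $\langle\cdot\rangle$ linearly to products of $X=\mu R/2+\delta$. By \eqref{Mexp} with $\Phi=1$, these series in $1/\mu$ are the asymptotic expansions of the true expectations at fixed $\tau$. They are therefore symmetric in their arguments. For distinct $y_i\in(-1/h,0)$ define, term by term,
\[
\varrho(y)=-\frac{s(y+\ii0)-s(y-\ii0)}{2\pi\ii\,g(y)},\qquad\br_m=\langle\varrho(y_1)\cdots\varrho(y_m)\rangle,\qquad\br=(\br_m)_{m\ge0}.
\]
Let $\mathcal S$ be the space of sequences $(f_m)_{m\ge0}$ in which $f_m$ is a formal sum of smooth homogeneous functions of $m$ distinct negative variables, with degrees in $\frac12\mathbb Z$ bounded above. It is a right $\cU$-module under $f_m\ell_k=-\sum_i\partial_{y_i}(y_i^{k+1}f_m)$.

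In the edge variables, the recursion for $B^0$ is the solution of \eqref{edge} about $s_0=-\sqrt{w(1+hw)}$. The parameters $N,p$ enter only through $s_0$ and $g=1+\tau hw$. The term of $\br_m$ coming from $\mu^{-k}$, where $k\ge-m$, is thus analytic in $(h,\tau h)$ at the origin. It is homogeneous of degree $-m-3k/2$ if $h$ is given degree $-1$. Expanding in $h$ gives
\begin{equation}\label{r}
\br=\sum_{j\ge0}h^j\br^{(j)},\qquad\br^{(j)}\in\mathcal S[\tau],\qquad
\br^{(0)}_m=\pi^{-m}\prod_i|y_i|^{1/2}+\text{lower degrees},
\end{equation}
and $\br^{(0)}$ is independent of $\tau$.

\begin{proposition}\label{Pd}
The map $D\mapsto\br^{(0)}D$ from $\cU$ to $\mathcal S$ is injective.
\end{proposition}
\begin{proof}
Suppose $D\ne0$ and $\br^{(0)}D=0$. The component $D'$ of highest weight then annihilates $\prod_{i\le m}|y_i|^{1/2}$ for all $m$. Let $\pi_k=\sum_iy_i^k$ for $k\in\mathbb Z$. On this product times a polynomial in the $\pi_j$, the field $\ell_k$ acts as multiplication by $-(k+\frac32)\pi_k$ plus a derivation that does not raise the degree of the polynomial. Write $D'$ in a Poincar\'e--Birkhoff--Witt basis. Its part of highest order must vanish under $\ell_k\mapsto-(k+\frac32)\pi_k$, because no polynomial relation among the $\pi_k$ holds for all $m$. This is a contradiction.
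\end{proof}

\begin{proposition}\label{Pe}
For $0<\theta<\frac12$ we have $\cN\br=\br\widehat A$, as Laurent series in $\epsilon$ with coefficients in $\mathcal S$.
\end{proposition}
\begin{proof}
Let $X_i=X(z_i/\mu)$. At fixed $N$ and $z_i<0$,
\[
\partial_p\E\prod_iX_i=\kappa\Cov\Big(\sum_l\log x_l,\prod_iX_i\Big)+\frac12\sum_j\E\prod_{i\ne j}X_i .
\]
Take the $z_i$ proportional to $N'$, integrate over $p'\in[c_1N',c_2N']$ with $1<c_1<c_2$, apply Proposition \ref{Pc} with $\Phi=1$, and compare powers of $N'$. This gives, term by term,
\begin{equation}\label{var}
\partial_p\Big\langle\prod_iX_i\Big\rangle=\kappa\int_{-\infty}^0\Big\langle(\delta(\zeta)-B^0(\zeta))\prod_iX_i\Big\rangle\frac{d\zeta}\zeta+\frac12\sum_j\Big\langle\prod_{i\ne j}X_i\Big\rangle .
\end{equation}
Continue analytically in the $z_i$ and take the jump across the cut in each. The last sum disappears, since its $j$-th term does not depend on $z_j$.

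To identify the integrand put $\widetilde M(I)=(\langle\delta(I)\varrho(y_1)\cdots\varrho(y_m)\rangle)_{m\ge0}$. The bracket satisfies \eqref{loop} for products $\Psi$ of $X$'s, with $\cD_\zeta$ acting by \eqref{K}. Taking the jump of \eqref{K} in $\eta$ gives
\[
\cD_\zeta\varrho(y)=-\partial_y\Big(\frac{\zeta g(y)}{\gamma(\zeta-g(y))}\varrho(y)\Big),
\]
which is the right action of the vector field $\cD_\zeta$ on densities. Hence $\widetilde M$ satisfies \eqref{rec}, with $\widetilde M(\emptyset)=\br$.

Expand the term coming from $\mu^{-k}$ in powers of $\epsilon$, at fixed $y$ and $\theta$. By the algebraic form of $B^0$ this is a Laurent series, convergent for small $\epsilon$. For the integrand of \eqref{var} the convergence is uniform near $[-\infty,0]$, so we may integrate termwise. A term of degree $e$ in $y$ carries $\epsilon^{3k+2m+2e}$, so different $k$ do not mix. Induction on $k$ and $|I|$ in \eqref{rec} now gives $\widetilde M(I)=\br B(I)$. The integrand is therefore $\br\,\mathcal C(\zeta)$.

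Finally, passing from densities in $z_i$ at fixed $z_i$ to densities in $y_i$ at fixed $y_i$ adds the first two terms of $A$. Thus $\partial_p\br=\br A$, and \eqref{dp} completes the proof.
\end{proof}

\begin{proposition}\label{Pf}
We have $\widehat A=\sum_{j\ge1}h^j\widehat A_j$ with $\widehat A_j\in\cU[\theta]$. There is a series $G=\sum_{j\ge0}h^jG_j$, with $G_j$ of the form stated in Theorem \ref{T2}, such that $\br=\br^{(0)}G$ and $\cN G=G\widehat A$.
\end{proposition}
\begin{proof}
By \eqref{r}, $\cN\br$ contains only positive integer powers of $h$, with coefficients polynomial in $\theta$. Compare successive powers of $\epsilon$ in Proposition \ref{Pe} and use Proposition \ref{Pd}. This proves the first claim.

In \eqref{rec}, each factor $\ell_k$ removes an argument, and only the term $M(\zeta,\zeta,I)$ adds one. A monomial $\ell_{k_1}\cdots\ell_{k_r}$ in $B(\zeta)$ therefore comes with $b\ge r-1$ factors $1/\mu$ from the second line of \eqref{rec}. Its power of $\epsilon$ is $3b+\sum(2k_i+3)\ge4r-3$. Since $\widehat A_j$ corresponds to $\epsilon^{2j+3}$, its order is at most $(j+3)/2\le2j$. The same count puts $\widehat A_1$ in the span of $\ell_1$ and $\ell_{-1}^2$.

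Suppose $\br^{(i)}=\br^{(0)}G_i$ for $i<j$, with $G_i$ of order at most $2i$. Then
\begin{equation}\label{ode}
\big((1-\theta)\partial_\theta+\tfrac{4j}3\big)\br^{(j)}=\br^{(0)}\sum_{i=1}^jG_{j-i}\widehat A_i .
\end{equation}
Modulo the space of all $\br^{(0)}D$ with $D$ of order at most $2j$, it follows that $\br^{(j)}$ is a constant multiple of $(1-\theta)^{4j/3}$. But $\br^{(j)}$ is a polynomial in $\tau=4\theta(1-\theta)$, so it takes the same value at $\theta=0$ and $\theta=1$. The multiple is therefore zero. This produces $G_j\in\cU[\tau]$, and $\cN G=G\widehat A$ by Proposition \ref{Pd}. Since $\br_0=1$, no $G_j$ with $j\ge1$ has a scalar term.

After division by $\pi^{-m}\prod|y_i|^{1/2}$, each homogeneous term of $\br_m^{(j)}$ lies in $\mathbb Q(y_1,\dots,y_m)[\tau,1/\beta]$. The weights in $G_j$ lie between $-2j$ and $j$. The system $\br^{(0)}G_j=\br^{(j)}$ is triangular in the weight. Its diagonal blocks are rational and independent of $\beta$, and are injective by the proof of Proposition \ref{Pd}. So the coefficients of $G_j$ lie in $\mathbb Q[\tau,1/\beta]$.

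It remains to compute $G_1$, which by \eqref{ode} has the form $\alpha_1\ell_1+\alpha_2\ell_{-1}^2$. From \eqref{edge}, $\langle s\rangle=s_0+s_1+s_2+\cdots$ with
\[
s_1=-\frac{qgs_0'}{2s_0},\qquad s_2=-\frac1{2s_0}\Big(s_1^2+qgs_1'-\frac{g^2s_0''}{4\kappa s_0}\Big).
\]
The term $s_1$ has no jump. Put $u=(5q^2+\kappa^{-1})/16$ and $v=(q^2(1+3\tau)-(1-\tau)/\kappa)/8$. Then
\[
-\frac{s_0+s_2}g=w^{1/2}-\frac u2w^{-5/2}+\frac h2\Big((1-2\tau)w^{3/2}-\big(v-(\tau+\tfrac12)u\big)w^{-3/2}\Big)+O(h^2).
\]
Apply $f\mapsto-\alpha_1(w^2f)'+\alpha_2f''$ to the $h^0$ term and compare with the $h^1$ term. The coefficient of $w^{3/2}$ gives $\alpha_1=(2\tau-1)/5$. That of $w^{-3/2}$ gives $\alpha_2=2v-(1+2\tau+\alpha_1)u=(\tau-3)/(10\kappa)$. This is \eqref{G1}.
\end{proof}

\begin{remark}
With $\lambda=(2/\beta)^{2/3}$, the substitution $w=\lambda\tilde w$, $s=-\lambda^{1/2}\tilde s$, $h=\tilde h/\lambda$ turns \eqref{edge} into the same equations for $4/\beta$. By Proposition \ref{Pd}, $G_j$ at $\beta$ is obtained from $\lambda^jG_j$ at $4/\beta$ by $\ell_k\mapsto\lambda^{-k}\ell_k$. This contains the duality between $\beta=1$ and $\beta=4$ observed in \cite{Bo1,Bo3}.
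\end{remark}

\section{The Laguerre $\beta$ ensemble}\label{S5}
Fix $m\ge1$. Let $\Gamma$ be the series $G^{-1}$ truncated after $h^m$, and put $H_{N,p}=\E_N\Gamma$. We will show that
\begin{equation}\label{const}
H_{N,p}-H_{N,\tilde p}=\cO(N^{-2(m+1)/3})\qquad\text{for all }p,\tilde p>N-1 .
\end{equation}

\subsection*{The case $p-N\ge N^{1/10}$}
Since $\cN G^{-1}=-\widehat AG^{-1}$, the series $\cN\Gamma+\widehat A\Gamma$ begins at $h^{m+1}$. Its coefficients are polynomial in $\theta$. By \eqref{evol} with $n$ large, and $\E_N=\cO(1)$,
\[
\partial_pH_{N,p}=\cO(\theta^3\epsilon^3h^{m+1}+p^{-m-2}).
\]
By \eqref{dp}, $4\theta^3\epsilon^3dp=-d\theta/(1-\theta)$. Integration gives \eqref{const} for $p,\tilde p\ge N+N^{1/10}$.

\subsection*{The case $p-N\le2N^{1/10}$}
\begin{proposition}\label{Pg}
Fix $\omega$, $L$ and $D\in\cU$. Uniformly in $\Phi\in\cT_L^1$, the function $d\mapsto\E_N[D\Phi]$ on $(-1,2N^{1/10}]$ is within $O(N^{-\omega})$ of a polynomial of bounded degree.
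\end{proposition}
\begin{proof}
A function holomorphic and $O(N^C)$ on $|d|\le N^{1/6}$ has this property, by Taylor's theorem. We reduce to that situation in three steps.

\emph{Freezing the scaling.} The variable $y$ is the image of the variable at $d=0$ under an affine map. On $|d|\le N^{1/6}$ this map is holomorphic in $d$ and within $O(N^{-1/6})$ of the identity. Such maps preserve $\cU$, send $\cT_L^1$ into $\cT_{L+1}^1$, and are generated by $\ell_{-1},\ell_0$. Expand in their two coefficients and bound the remainder by Proposition \ref{Pb}. We may thus assume that $y$ is defined with the values of $\mu,\sigma$ at $d=0$.

\emph{Smoothing.} Let $P$ be the density of the variables $u_i=\log x_i$, and $T=1+\sum x_i$. Integrate $\sum_{i\le j}\partial_{u_i}(T^kP)$ over $x_1>\dots>x_N$. As $P$ vanishes on the walls and $\kappa a+1>0$,
\[
\beta\,\E\Big[T^k\sum_{i\le j<l}\frac{x_i}{x_i-x_l}\Big]\le\kappa\,\E T^{k+1}\qquad(1\le j<N).
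\]
Hence $\int T^k|\nabla P|\,du\le N^{C_k}$. Let $\Phi_\flat(u)$ be the average of $\Phi(u+N^{-r}Z)$, where the $Z_i$ are independent with a common smooth density supported in $[-1,1]$. Then $\Phi_\flat$ depends only on the points above $-L-1$. Integration by parts gives $\E[D(\Phi-\Phi_\flat)]=\int(\Phi-\Phi_\flat)SP\,du$, with $S$ smooth and $|S|+|\nabla S|\le(NT)^C$. Moving the translation onto $SP$ bounds this by $N^{-r}\sum_i\|\partial_{u_i}(SP)\|_{L^1}$, which is $O(N^{-\omega})$ for a fixed large $r$. So we may replace $D\Phi$ by $\Psi=D\Phi_\flat$. This is defined for any number of points up to $N$, and $|\Psi|+|\nabla\Psi|\le(NT)^{C'}$.

\emph{Localisation.} Let $l=\lfloor N^{2/3}\rfloor$. Outside an event of probability smaller than any power of $N$, all entries \eqref{tri} satisfy $b_k\le(\E b_k^2)^{1/2}+N^{1/10}$. Then $b_k\le b:=\sqrt N-N^{1/6}/5$ for $k\ge l$. Let $\mathsf J_t$ be $\mathsf J$ with $b_{2l}$ multiplied by $t\in[0,1]$. If $v$ is a unit eigenvector of $\mathsf J_t$ with eigenvalue $\lambda\ge2\sqrt N-1$, then $\lambda|v_k|\le b(|v_{k-1}|+|v_{k+1}|)$ for $k>l$. Downward induction from $v_{2N+1}=0$ gives
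\[
|v_k|\le\frac b{\lambda-b}|v_{k-1}|\le(1-cN^{-1/3})|v_{k-1}|\qquad(k>l).
\]
So $|v_{2l}|\le e^{-cN^{1/3}}$, and such eigenvalues move with $t$ at speed $O(\sqrt Ne^{-cN^{1/3}})$. The lower block of $\mathsf J_0$ has norm at most $2b$, so it has no such eigenvalue. Eigenvalues below $2\sqrt N-1$ do not affect $\Psi$. With an error $O(N^{-\omega})$ in expectation, we may therefore replace $\Psi$ by its value $\Psi_0$ on the upper $2l\times2l$ block.

The law of $b_1,\dots,b_{2l-1}$ has density $e^{\kappa dY}/\E^0e^{\kappa dY}$ relative to its law $\E^0$ at $d=0$. Here $Y$ is $\sum_{j\le l}\log b_{2j-1}^2$, centred under $\E^0$. These $b_{2j-1}^2$ are independent gamma variables with shapes of order $N$. Hence $\log\E^0e^{tY}=O(l|t|^2/N)=O(1)$ for complex $t=O(N^{1/6})$. By the Cauchy--Schwarz inequality, $\E\Psi_0$ extends holomorphically to $|d|\le N^{1/6}$ and is $O(N^C)$ there.
\end{proof}

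The coefficients of $\Gamma$ are holomorphic and bounded on $|d|\le N^{1/6}$. So $H_{N,N+d}(D\Phi)$ is also within $O(N^{-\omega})$ of a polynomial of bounded degree. Take $\omega=m+1$. By the first case, this polynomial is within $O(N^{-2(m+1)/3})$ of a constant on $[N^{1/10},2N^{1/10}]$. Its degree being bounded, the same holds on $[-1,2N^{1/10}]$. This proves \eqref{const}.

\subsection*{Changing $N$}
As $p\downarrow N-1$ the exponent $\kappa a$ tends to $-1$, and $(\kappa a+1)x^{\kappa a}dx$ tends on bounded intervals to the unit mass at $0$. Apply this to the smallest eigenvalue $x_N$, using $(x_i-x_N)^\beta\le x_i^\beta$ for dominated convergence. In the limit $x_N=0$, and the other $N-1$ points have weight $x^{\beta-1}e^{-\kappa x}$. This is the Laguerre ensemble with $(N,p)$ replaced by $(N-1,N)$.

The parameters \eqref{scale} are symmetric in $N$ and $p$, and a point at $x=0$ does not affect $\cT_L$. Hence $H_{N,p}(D\Phi)\to H_{N-1,N}(D\Phi)$. With \eqref{const} this gives
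\[
H_{N,N}-H_{N-1,N-1}=\cO(N^{-2(m+1)/3}).
\]
For fixed $\Phi$ and $D$ we have $H_{N,N}(D\Phi)\to\E_\infty[D\Phi]$, by \cite[Theorem 1.4]{RRV} and the uniform integrability in Proposition \ref{Pa}(ii). Summing the differences and using \eqref{const} again, $H_{N,p}=\E_\infty+\cO(h^{m-1/2})$ for all $p>N-1$. Multiplication on the right by $\sum_{j\le m}h^jG_j$ gives
\[
\E_N=\sum_{j\le m}h^j\,\E_\infty G_j+\cO(h^{m-1/2}).
\]
Passing to the limit in Proposition \ref{Pb} shows that $|\E_\infty[D\Phi]|\le C(\E_\infty\Phi^2)^{1/2}$. We may therefore replace $m$ by $m+2$ and discard the last two terms, which proves \eqref{main}. The same bound gives the $L^2$ densities by the Riesz theorem. The bounded elements of $\cT_L$ form an algebra generating the $\sigma$-field of configurations in $(-L,\infty)$, so the supremum over $\cT_L^1$ is the total variation norm.

\section{The Gaussian $\beta$ ensemble, and Theorem \ref{T1}}\label{S6}
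In the Laguerre density put $x=N'+p'+\sqrt{2p'}\,\tilde x$ and let $p\to\infty$ at fixed $N$. By Laplace's method the $\tilde x_i$ converge in law to the Gaussian ensemble. The variables $y_i$ and the parameters $h,\tau$ converge to their Gaussian counterparts. For fixed $N$, $D\Phi$ is bounded and continuous. Since \eqref{main} is uniform in $p$, it passes to the limit. This completes the proof of Theorem \ref{T2}.

For Theorem \ref{T1}, let $u_{N,D}(t)$ be the integral of $F(n(t))$ against the signed measure $\E_ND$, for $N\le\infty$. Apply Theorem \ref{T2} to $F(\min(n(t),N))$. This loses a fixed power of $N$, which is recovered by increasing $m$. The truncation changes the limit terms by less than any power of $N$, since $n(t)$ has all moments. Thus
\begin{equation}\label{uD}
u_{N,D}=\sum_{j\le m}h^ju_{\infty,G_jD}+O(h^{m+1})\qquad\text{uniformly in }t\ge-L .
\end{equation}
For a test function $\chi$ and $y_1>\dots>y_N$, consider the Lipschitz function
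\[
\Phi_\chi=\int\chi(t)F(n(t))\,dt=F(0)\int\chi+\sum_k(F(k)-F(k-1))\int_{-\infty}^{y_k}\chi .
\]
It satisfies $\ell_k\Phi_\chi=\Phi_{(t^{k+1}\chi)'}$. Integration by parts at finite $N$ therefore gives $u_{N,D\ell_k}=-t^{k+1}u_{N,D}'$ in the sense of distributions. By \eqref{uD} the same holds for $N=\infty$.

Taking $k=-1$ repeatedly shows that all these functions are smooth and that \eqref{uD} may be differentiated. Also $u_{\infty,G_j}=\mathcal P_ju_\infty$, where $\mathcal P_j$ is obtained from $G_j$ by reversing each monomial and substituting $\ell_k\mapsto-t^{k+1}\partial_t$. This proves \eqref{uexp} and \eqref{P1}. The choice $F(n)=n$ gives \eqref{dens}.

For optimality let $f$ be $F_\beta'$ or $\rho_\infty$. We claim that $1,f,tf,t^2f,f'$ are linearly independent. By Proposition \ref{Pa} and \eqref{Im}, $f$ has all moments on $(0,\infty)$, and $\int_{\mathbb R}f/(1+t^2)<\infty$. Integrating a linear relation towards $+\infty$ shows that its constant term vanishes. A nontrivial relation would then make $f$ the exponential of a polynomial. Since $\infty>\int_t^\infty f\ge1-F_\beta(t)\ge e^{-Ct^{3/2}}$ for large $t$, that polynomial is linear and decreasing. This contradicts the integrability at $-\infty$.

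Now, locally uniformly and together with its derivative,
\[
u_N((1+\alpha)t+\alpha')-u_\infty(t)=(\alpha t+\alpha')u_\infty'+h\mathcal P_1u_\infty+o(h+|\alpha|+|\alpha'|)
\]
as $N\to\infty$ and $\alpha,\alpha'\to0$. The coefficient of $\partial_t^2$ in $\mathcal P_1$ has modulus at least $2/(5\beta)$. By the claim, the right side and its derivative each have supremum at least $ch$ on a fixed compact interval. This completes the proof of Theorem \ref{T1}.

\begin{remark}
Choosing $F$ to be the indicator of $\{n<k\}$ gives the distribution of the $k$-th largest eigenvalue. Choosing $F(n)=(1-\xi)^n$, $0\le\xi\le1$, gives the generating function of \cite{Bo3}. The remainder stated there carries an additional factor $e^{-t}$. We have proved only uniformity in $t\ge-L$.
\end{remark}

\section{More general invariant ensembles}\label{S7}
We prove Theorem \ref{T3} by deforming the potential at fixed $N$. Let $V_t=(1-t)x^2/2+tV$ for $0\le t\le1$. The corresponding $\nu_t$, $Q_t$ and $U_t$ are affine in $t$. Choose a convex complex neighbourhood $\Omega$ of $[-2,2]$ in which $V$ is holomorphic and no $Q_t$ vanishes. Choose compact intervals with $[-2,2]\subset\operatorname{int}J'$, $J'\subset\operatorname{int}J$ and $J\subset\Omega$.

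Let $\E_t$ refer to the ensemble for $V_t$ restricted to $J$, with $y=\lambda(x-2)$ and $\lambda=(NQ_t(2))^{2/3}$. Put $\sM=\sum\delta_{x_i}-N\nu_t$ and $\Delta f(x,x')=(f(x)-f(x'))/(x-x')$. All estimates are uniform in $t$, and \emph{negligible} means smaller than any power of $N$. We use one consequence of the rigidity theorem \cite[Theorem 2.4]{BEY}, which holds for all $\beta>0$. For the unrestricted ensembles at $t=0,1$ and any $e>0$, the probability that some $|x_i|$ exceeds $2+N^{e-2/3}$ is negligible.

\subsection*{A priori bounds}
Outside an event of negligible probability,
\begin{equation}\label{conc}
|\sM(f)|\le N^{2/3}\|f\|_{C^1(J)}\ \text{ for all }f,\qquad x_1,\dots,x_N\in J' .
\end{equation}
This is standard, and we recall the argument to show the uniformity. The density is proportional to $\exp(-\kappa\mathcal E-\kappa N\sum U_t(x_i))$, where $\mathcal E=-\iint_{x\ne x'}\log|x-x'|\,d\sM\,d\sM$. Jensen's inequality against $\nu_t^{\otimes N}$ bounds the normalisation below by $e^{-CN}$. Spread each point over a circle of radius $N^{-2}$, and write the energy of the resulting neutral charge as a Dirichlet integral. This gives $\mathcal E\ge c|\sM(f)|^2/\|f\|^2_{C^1}-CN\log N$, which proves the first claim.

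Given the other points, $x_1$ has density proportional to $\exp(-\kappa NU_t(x)+\beta\sM'(\log|x-\cdot|))$, where $\sM'=\sM-\delta_{x_1}$. We may assume $|\sM'(f)|\le2N^{2/3}\|f\|_{C^1}$. Smoothing the logarithm at scale $N^{-1/6}$ bounds the second term above by $CN^{5/6}$. Jensen's inequality against $\nu_t$ bounds the normalisation below by $e^{-CN^{2/3}}$. As $U_t\ge c$ on $J\setminus J'$, the second claim follows.

For $\psi$ holomorphic in $\Omega$ put $\cD_\psi=\sum\psi(x_i)\partial_{x_i}$. Cut $\psi$ off outside $J'$ and integrate by parts. Up to negligible terms,
\begin{equation}\label{loopV}
\kappa N\,\E_t[\sM(\Xi\psi)\Psi]=\E_t\big[\cD_\psi\Psi+\Psi\big(\kappa\,\sM^{\otimes2}(\Delta\psi)+(1-\kappa)(N\nu_t+\sM)(\psi')\big)\big],
\end{equation}
where $\Xi\psi=V_t'\psi-2\int\Delta\psi(\cdot,x')\,d\nu_t(x')$. On $(-2,2)$ we have $\Xi\psi(x)=2\,\mathrm{PV}\!\int\psi(x')\,d\nu_t(x')/(x-x')$. So for $f$ holomorphic in $\Omega$, the equation $\Xi\psi=f+\text{const}$ has the unique holomorphic solution
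\[
\psi(x)=\frac1{Q_t(x)}\int_{-2}^2\frac{\Delta f(x,x')\,dx'}{\pi\sqrt{4-x'^2}} .
\]
Take $f=f_1$ and $\Psi=\Phi\prod_{j=2}^m\sM(f_j)$. We have $\cD_\psi\sM(f_j)=(N\nu_t+\sM)(\psi f_j')$. Also $\sM^{\otimes2}(\Delta\psi)$ is a contour integral of $\psi(z)\sM((z-\cdot)^{-1})^2$, at the cost of shrinking $\Omega$. Thus \eqref{loopV} is a recursion of the same shape as \eqref{rec} for the functionals $M_m(\Phi)=\E_t[\Phi\prod_{j\le m}\sM(f_j)]$. It expresses $M_m$ through $M_{m-1}$ and $M_{m-2}$ with $N$-independent coefficients, through $N^{-1}$ times $M_{m+1}$, $M_m$ and $M_{m-1}$, and through
\[
\frac1{\kappa N}M_{m-1}\cD_\psi,\qquad\cD_\psi=\sum_{k\ge0}\frac{\lambda^{1-k}\psi^{(k)}(2)}{k!}\,\ell_{k-1}.
\]
First take $\Phi=1$. By \eqref{conc}, a term of the iteration with $b$ factors $N^{-1}$ is $O(N^{2(m+b)/3-b})$. Iterating until $b=2m$ shows that each $\sM(f)$ has bounded moments.

Next put $z=2+w/\lambda$ and $s(w)=\lambda^{-1}(\sum(z-x_i)^{-1}-NV_t'(z)/2)$. Integration by parts with $\psi=(z-x)^{-1}$ gives, at $w=\ii$ and up to negligible terms,
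\[
\E_t\Big[\big(s^2+qs'+N\lambda^{-2}\sM(\Delta V_t'(z,\cdot))+O(1)\big)\Psi+\frac1\kappa\sum_i\frac{\partial_{y_i}\Psi}{w-y_i}\Big]=0 .
\]
Here we used $V_t'(z)^2-4\nu_t(\Delta V_t'(z,\cdot))=Q_t(z)^2(z^2-4)$. Since $\sum(1+y_i^2)^{-1}\le1+|s(\ii)|$, the choice of $\Psi$ in Proposition \ref{Pa}(i) again bounds all moments of $s(\ii)$.

Fix a small $e>0$, and for the moment require the $\phi_j$ in $\Phi$ to be supported in $(-L,N^e)$. Vector fields may then be cut off outside $(-L-1,2N^e)$. Repeat the proof of Proposition \ref{Pb} with $g=1$, calling a point near if it lies in $(-L-2,2N^e+1)$. There are $O(N^{2e}(1+|s(\ii)|))$ near points, and the others satisfy $|y-y_j|\ge cN^{-e}|\ii-y_j|$ on the support of the field. The conclusion follows with an extra factor $N^{Ce}$, where $C$ does not depend on $e$. From now on $\cO$ allows such a factor.

\subsection*{The deformation}
With a dot denoting $\partial_t$,
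\[
\partial_t\E_t[\Phi]=-\kappa N\Cov_t(\sM(\dot V),\Phi)+(\dot\lambda/\lambda)\,\E_t[\ell_0\Phi].
\]
Iterate the recursion as in Proposition \ref{Pc}. To any order, the right side is $\E_t$ times a series in $N^{-1/3}$ whose coefficients lie in $\cU$ and are continuous in $t$. By the count in the proof of Proposition \ref{Pf}, the only terms that do not tend to zero are $-\lambda\psi(2)\ell_{-1}+(\dot\lambda/\lambda-\psi'(2))\ell_0$, where $\Xi\psi=\dot V+\text{const}$. Differentiating the identity $U_t=0$ on $[-2,2]$ in $t$ and integrating by parts shows that
\[
\psi(x)\,Q_t(x)\frac{\sqrt{4-x^2}}{2\pi}=-\dot\nu([x,2]).
\]
Hence $\psi(2)=0$ and $\psi'(2)=\frac23\dot Q(2)/Q_t(2)=\dot\lambda/\lambda$, so both terms vanish. Therefore
\[
\partial_t\E_t=\sum_{j=1}^mN^{-j/3}\,\E_tA_j^V(t)+\cO(N^{-(m+1)/3}).
\]
By the same count, $A_1^V$ is a multiple of $\ell_{-1}$ and $A_2^V$ is a combination of $\ell_1$ and $\ell_{-1}^2$. Integrating in $t$ and iterating expresses $\E_1$ as $\E_0$ times a series whose first two corrections have the same form.

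At $t=0,1$ the restriction to $J$ has a negligible effect. This follows from rigidity, since the adjoints of the cut-off fields have coefficients bounded by a power of $N$. Theorem \ref{T2} applies to $\E_0$ after a shift $O(N^{-1/3})$ and a dilation $1+O(N^{-1})$, which we expand by Taylor's theorem. Thus $\E_1$ is $\E_\infty$ times a series in $N^{-1/3}$, still with first two corrections of the stated form. The multiple of $N^{-1/3}\ell_{-1}$ is cancelled by a shift $x\mapsto x-c/N$.

The factor $N^{Ce}$ is removed by taking one more term and then $e$ small. Finally, a general $\Phi\in\cT_L^1$ agrees with one of the restricted kind unless $y_{\max}>N^e/2$. This event is negligible under $\E_N^V$ by rigidity. It is negligible under each $\E_\infty D$ by the tail of $F_\beta$ and the $L^2$ bound. This proves Theorem \ref{T3}.

\begin{thebibliography}{99}
\bibitem{BFG} F. Bekerman, A. Figalli and A. Guionnet, \emph{Transport maps for $\beta$-matrix models and universality}, Comm. Math. Phys. \textbf{338} (2015).
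\bibitem{Bo1} F. Bornemann, \emph{Asymptotic expansions of the limit laws of Gaussian and Laguerre (Wishart) ensembles at the soft edge}, arXiv:2403.07628.
\bibitem{Bo2} F. Bornemann, \emph{Asymptotic expansions of Gaussian and Laguerre ensembles at the soft edge II: level densities}, arXiv:2503.12644.
\bibitem{Bo3} F. Bornemann, \emph{Asymptotic expansions of Gaussian and Laguerre ensembles at the soft edge III: generating functions}, SIGMA \textbf{22} (2026), 047.
\bibitem{BG} G. Borot and A. Guionnet, \emph{Asymptotic expansion of $\beta$ matrix models in the one-cut regime}, Comm. Math. Phys. \textbf{317} (2013).
\bibitem{BEY} P. Bourgade, L. Erd\H os and H.-T. Yau, \emph{Edge universality of beta ensembles}, Comm. Math. Phys. \textbf{332} (2014).
\bibitem{BH} P. Bourgade and J. Huang, \emph{Loop equations characterize random matrix statistics}, arXiv:2607.07617.
\bibitem{BMP} P. Bourgade, K. Mody and M. Pain, \emph{Optimal local law and central limit theorem for $\beta$-ensembles}, arXiv:2103.06841.
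\bibitem{DE} I. Dumitriu and A. Edelman, \emph{Matrix models for beta ensembles}, J. Math. Phys. \textbf{43} (2002).
\bibitem{EK} N. El Karoui, \emph{A rate of convergence result for the largest eigenvalue of complex white Wishart matrices}, Ann. Probab. \textbf{34} (2006).
\bibitem{FRS} P.J. Forrester, A.A. Rahman and B.-J. Shen, \emph{Edge density expansions for the classical Gaussian and Laguerre ensembles}, arXiv:2603.22974.
\bibitem{FT} P.J. Forrester and A.K. Trinh, \emph{Optimal soft edge scaling variables for the Gaussian and Laguerre even $\beta$ ensembles}, arXiv:1812.07750.
\bibitem{JM} I.M. Johnstone and Z. Ma, \emph{Fast approach to the Tracy--Widom law at the edge of GOE and GUE}, Ann. Appl. Probab. \textbf{22} (2012).
\bibitem{Kw} H.-G. Kwak, \emph{Operator limits of random matrices: edge universality and sharp approximations}, arXiv:2610.35808.
\bibitem{LR} M. Ledoux and B. Rider, \emph{Small deviations for beta ensembles}, Electron. J. Probab. \textbf{15} (2010).
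\bibitem{LMZ} J. Liu, Q. Mao and L. Zhang, \emph{Edgeworth expansions of extreme eigenvalue distributions for random unitary ensembles}, arXiv:2609.39169.
\bibitem{Ma} Z. Ma, \emph{Accuracy of the Tracy--Widom limits for the extreme eigenvalues in white Wishart matrices}, Bernoulli \textbf{18} (2012).
\bibitem{RRV} J. Ram\'irez, B. Rider and B. Vir\'ag, \emph{Beta ensembles, stochastic Airy spectrum, and a diffusion}, J. Amer. Math. Soc. \textbf{24} (2011).
\bibitem{Sh} M. Shcherbina, \emph{Change of variables as a method to study general $\beta$-models: bulk universality}, J. Math. Phys. \textbf{55} (2014).
\bibitem{TWc} \emph{Tracy--Widom calculus, noncommutative algebra, and Edgeworth expansions for unitary ensembles}, preprint, arXiv:2612.24577.
\bibitem{Zh} C. Zhong, \emph{Large deviation bounds for the Airy point process}, arXiv:1910.00797.
\end{thebibliography}
\end{document}
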